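# A (5/6 − ε)-approximation for the maximum traveling salesman problem with any fixed number of objectives

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed number of objectives and every ε > 0, we give a randomized (5/6 − ε)-approximation for the maximum traveling salesman problem on undirected graphs and a randomized (2/3 − ε)-approximation on directed graphs. The previous multiobjective ratios were 2/3 and 1/2. The undirected result also improves the ratio 4/5 for the classical problem with one objective.

## 1. Introduction

An instance of $k$-MaxSTSP is a complete undirected graph with weights $w_1,\dots,w_k:E\to\mathbb N$. In $k$-MaxATSP the graph is directed. A set of tours is an *$\alpha$-approximate Pareto set* if, for every tour $R$, it contains a tour $T$ with $w_i(T)\ge\alpha w_i(R)$ for all $i$. A *randomized $\alpha$-approximation* finds such a set in polynomial time with probability at least $1/2$.

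**Previous results.** For general fixed $k$, Manthey [9] obtained the ratios $2/3-\varepsilon$ for undirected graphs and $1/2-\varepsilon$ for directed graphs. Glaßer, Reitwießner and Witek [7] improved them to $2/3$ and $1/2$. To my knowledge these are the best ratios known.

For $k=1$, the best undirected ratio is $4/5$, due to Dudycz, Marcinkowski, Paluch and Rybicki [5]. For directed graphs, $2/3$ was proved in [8] and, more simply, in [11]. Paluch [10] gives $7/10$ and announced $3/4$ in an earlier preprint.

**Theorem 1.** For every fixed $k\ge1$ and $\varepsilon>0$:

1. $k$-MaxSTSP has a randomized $(5/6-\varepsilon)$-approximation.
2. $k$-MaxATSP has a randomized $(2/3-\varepsilon)$-approximation.

Part 1 is an improvement for every $k\ge1$. Part 2 is an improvement for every $k\ge2$, but not for $k=1$. The degree of the polynomial running time depends on $k$ and $\varepsilon$.

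Both parts follow from a rounding theorem. A *linear forest* is a union of vertex-disjoint paths. For a vector $y$ on the edges, $y[U]$ is its sum over the edges inside $U$, and $y(\delta(U))$ is its sum over the edges leaving $U$.

**Theorem 2.** Let $y\ge0$ be a vector on the $m$ edges of a simple graph. Suppose that, for all vertices $v$ and nonempty vertex sets $U$,
$$y(\delta(v))\le5,\qquad y[U]\le\min\{3(|U|-1),\ \tfrac52|U|-1\}.$$

(a) The vector $y/3$ is a convex combination of linear forests.

(b) For every $\varepsilon>0$ there are a constant $C$ and a randomized polynomial-time algorithm that, given $y$, returns a linear forest $F$ containing all edges with $y_e=3$, such that
$$\mathbb E\,|w(F)-w\cdot y/3|\le\varepsilon m+C\qquad\text{for every }w\in[0,1]^E.$$

Applying (a) to $y=\frac52x$ shows that the forest polytope with degree bounds 2 has integrality gap at most $6/5$. For arbitrary degree bounds, Thiery, Traub and Widmer [13] prove the bound $8/5$ for the relaxation with blossom constraints.

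**Origins of the ideas.** Splitting a multigraph of degree five into three linear forests is the starting point of [5], where dense sets of three or four vertices obstruct the ratio $5/6$. For simple graphs see [6]. We avoid these obstructions by rounding gradually along linear dependencies, as Beck and Fiala do [2]. We split along small cuts, as in Schrijver's proof of the matching polytope theorem [12]. We also allow one vertex at a time to exceed its degree bound, which resolves the parity obstructions. Lemma 3 is a local relative of the path-colouring theorem of [8]. Cutting long alternating paths to obtain concentration follows [4], and guessing heavy edges follows [7, 9].

## 2. States

Consider a loopless multigraph with edge values $y_e>0$. Edges whose value becomes zero are deleted. Put $d(v)=y(\delta(v))$, and call an edge *full* if its value is 3.

Each vertex is *live* or *dead*, and $V$ denotes the set of live vertices. The *slack* of a live vertex is $s(v)=\max\{0,5-d(v)\}$. For $U\subseteq V$ put
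$$\kappa(U)=y(\delta(U))+\sum_{v\in U}s(v).$$

We call $y$ a *state* if the following hold.

- **(S1)** All values are at most 3. A dead vertex with at least two edges has $d\le2$. Every live vertex has $d\le5$, with at most one exception $p$, called *open*. An open vertex has exactly two edges, a full edge $pp'$ and an edge $pz$, where $p'$ and $z$ are distinct live vertices.
- **(S2)** $y[U]\le3(|U|-1)$ for all $U\subseteq V$ with $2\le|U|\le4$.
- **(S3)** $\kappa(U)\ge2$ for all nonempty $U\subseteq V$.

If $p$ is open, then $y(pz)>2$. If $U$ has no open vertex, then $\kappa(U)=5|U|-2y[U]$. So the input of Theorem 2 is a state in which all vertices are live.

A *solution* is a linear forest that contains all full edges and has degree at most one at every dead vertex. We call $y$ *roundable* if some random solution contains each edge $e$ with probability $y_e/3$.

A set of three or four live vertices is *tight* if equality holds in (S2). We use two observations.

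**(O1)** Each vertex of a tight 3-set has value at least 3 on its edges inside the set. A tight 3-set that meets $\{p',p,z\}$ equals it.

The first claim follows from (S2) for the other two vertices. For the second, both $p'$ and $z$ have value less than 3 apart from their edge to $p$, so the set contains $p$. A 3-set containing $p$ but not both its neighbours has value at most 5.

**(O2)** For a 4-set $U$ that does not contain $\{p',p,z\}$, (S2) follows from the other conditions, and $U$ is tight only if $\kappa(U)=2$.

Indeed, if $p\notin U$ then $\kappa(U)=20-2y[U]$. If $U$ contains $p$ and at most one of its neighbours, then $y[U]\le5+3$.

## 3. A colouring lemma

In this section the graph is simple, $y$ is integral, and the full edges form a perfect matching of $V$. The non-full edges at each vertex have total value at most 2. We do not assume (S3).

The ends of a full edge are *mates* and form a *pair*. Replace each non-full edge $e$ by $y_e$ parallel *unit edges*. A *region* is a set of pairs connected by unit edges. It is *seeded* if one of its vertices has a dead neighbour or fewer than two unit edges.

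Fix $\ell\in\mathbb N\cup\{\infty\}$. A partial colouring of the unit edges with three colours is *good* if:

- adjacent edges have different colours, and
- no colour class together with the full edges contains a cycle with at most $\ell$ unit edges.

**Lemma 3.** Given a good colouring and a seeded region, there is a good colouring that colours exactly the previously coloured edges and the edges meeting the region. It differs from the given colouring only on edges meeting the region and edges adjacent to them.

*Proof.* We first show that an uncoloured edge $e=uv$ can be coloured, recolouring at most one adjacent edge, in each of two situations.

(i) *An end of $e$ is dead, or has a mate with no coloured edge.* Then $e$ cannot lie on a monochromatic cycle. It has at most two adjacent unit edges, so a colour is available.

(ii) *Both ends are live and $u$ has no coloured edge.* Call a colour *blocked* if using it on $e$ closes a forbidden cycle. Every blocked colour occurs at the mate $u'$ of $u$, so at most two are blocked. Hence $e$ can be coloured directly unless, after renaming, colours 1 and 2 are blocked and an edge $f=vx$ has colour 3.

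One of the colours 1 and 2, say 1, is absent at $x$. In the graph of full edges and edges of colour 1, the component of $v$ is a path ending at $u$. This path avoids $x$, because $x\ne u$ and its inner vertices have edges of colour 1. So we may recolour $f$ with 1. The edges at $u'$ have colours 1 and 2, so $e$ can now receive colour 3.

Now uncolour the edges meeting the region. We remove these edges from the graph one at a time, as follows.

An edge with a dead end can be removed under (i). Suppose a pair has a vertex with at most one remaining unit edge. Remove that edge under (i) or (ii), and then remove the edges at the mate under (i). Every neighbouring pair now has a vertex with at most one remaining edge.

Since the region is seeded and connected, all its edges are eventually removed. Colour them in the reverse order. ∎

In particular, if every component of the live graph is seeded, then $y$ is roundable. Take $\ell=\infty$ and add a uniformly random colour class to the full edges.

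## 4. Reductions

Shifting value between two parallel edges preserves all conditions. Every state is therefore a convex combination of states on simple graphs.

The following reductions apply to states on simple graphs. Each comes with a *lift*, which turns solutions of the smaller state into solutions of the original one.

**R1 (small cut).** Let $\emptyset\ne U\subseteq V$ and $y(\delta(U))\le2$. The *outer* state contracts $U$ to one dead vertex. The *inner* state contracts everything outside $U$ to one dead vertex. If there is an open vertex, then $p',p,z$ lie on the same side of the cut. So both are states.

Suppose the inner state is roundable. An outer solution uses at most one edge of $\delta(U)$. Sample an inner solution conditioned on using the same edge, or no such edge, and take the union. No cycle crosses the cut. If the outer marginals are $y/3$, then so are all marginals.

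**R2 (full edge with a dead end).** The dead end has no other edge. Contract the edge to a dead vertex, which has $d\le2$. The lift adds the edge back.

**R3 (tight 3-set with a full edge).** Let $T=\{a,b,c\}$ be tight, with $ab$ full. If $T=\{p',p,z\}$, take $a=p$ and $b=p'$. Merge $a$ and $b$ into a live vertex $h$, and replace the edges inside $T$ by a full edge $hc$.

Let $e_a$ and $e_b$ be the values leaving $T$ at $a$ and $b$. Since $y(ac)+y(bc)=3$, condition (S1) gives
$$e_a\le y(bc),\qquad e_b\le y(ac),\qquad e_a+e_b\le2.$$
The lift keeps $ab$ and replaces $hc$ as follows.

- If the solution has a second edge at $h$ and it comes from $a$, use $bc$.
- If that edge comes from $b$, use $ac$.
- If there is no such edge, use $bc$ with probability $(y(bc)-e_a)/(3-e_a-e_b)$, and $ac$ otherwise.

This gives the marginals $y(bc)/3$ and $y(ac)/3$.

**R4 (a special triangle).** Suppose there is no open vertex, and $T=\{a,b,c\}\subseteq V$ satisfies $y(ac)=y(bc)=5/2$, $y(ab)=1$ and $d(a)=d(b)=5$. Delete $c$ and make $ab$ full.

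Let $I_a$ and $I_b$ indicate whether the solution has a second edge at $a$ and at $b$. The lift uses the triangle $T$ with one edge omitted. It omits $bc$ with probability $(1-I_a)/3$, omits $ac$ with probability $(1-I_b)/3$, and omits $ab$ otherwise. Degrees stay at most two. Since $\mathbb EI_a=\mathbb EI_b=1/2$, the marginals are correct.

**R3 and R4 produce states.** Each end of the new full edge has value at most 2 on its other edges, which gives (S1).

For (S3), a set containing exactly one end has $\kappa\ge3$. A set containing both ends has the same cut as the corresponding old set containing $T$, and no less slack.

For (S2), a 2-set containing one end has value at most 2, and a 3-set containing one end has value at most 5. A 3-set consisting of both ends and a vertex $x$ has value $y[T\cup\{x\}]-3\le6$. If $p$ is still open, then $\{p',p,z\}$ together with one end has value at most 8. The other 4-sets are unchanged or covered by (O2).

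Call a state *elementary* if it has exactly one dead vertex $r$, with $d(r)\le2$, and if $1\le|V|\le4$ and $y[V]=3(|V|-1)$.

**Lemma 4.** Elementary states on simple graphs are roundable.

*Proof.* This is immediate for $|V|\le2$. Otherwise put $x=y/3$ inside $V$, and join a new vertex to $V$ with values that make every $x$-degree equal to 2. By (S1) and (S2), all values lie in $[0,1]$.

The vertices of the fractional 2-factor polytope are half-integral, and their fractional edges form an even number of disjoint odd cycles [1]. On at most five vertices they are therefore Hamiltonian cycles. So there is a random Hamiltonian path of $V$ with marginals $y/3$. Each neighbour $v$ of $r$ is an end of this path with probability at least $(1+y(vr))/3$.

Let $Z$ be a set of neighbours of $r$, and put $\beta=\sum_{v\in Z}y(vr)\le2$. The path has an end in $Z$ with probability at least $\beta/3$. This is clear for $|Z|=1$. For $|Z|\ge2$ the probability is at least $(|Z|+\beta)/6\ge\beta/3$.

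By the fractional form of Hall's theorem, we can select at most one end of the path so that each $v$ is selected with probability $y(vr)/3$. Join the selected end to $r$. ∎

## 5. Reduced states

A state is *rooted* if it has exactly one dead vertex $r$, with $d(r)=2$, and no live vertex has slack.

A state is *reduced* if its graph is simple, R2–R4 do not apply, and $y(\delta(U))>2$ for every nonempty $U\subseteq V$. We allow one exception to the last condition: it may fail for $U=V$ if the state is not elementary and either is rooted or has $\kappa(V)>2$.

Thus (S3) is strict in a reduced state, except for $U=V$ in a rooted state. The full edges form a matching inside $V$. Call a live vertex *paired* if it lies on a full edge, and *free* otherwise. If $p$ is open, then $2<y(pz)<3$.

**Tight sets.** A tight 3-set has no full edge, so each of its vertices has value more than 3 inside it. It is therefore a triangle of free vertices, and less than 2 leaves it at each vertex. Tight triangles are disjoint: a single common vertex would have degree above 6, and two common vertices would have total degree at least 12.

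By (O2), a tight 4-set has the form $W=\{p',p,z,v\}$. The set $\{p',p,z\}$ is not tight, so $v$ sends more than 3 into it. The total value leaving $\{p',p,z\}$ is less than 5. Hence $W$ is unique and disjoint from all tight triangles. Both $zv$ and $p'v$ are present and not full.

**The auxiliary graph.** Form a multigraph $\Gamma$ by deleting the full edges and contracting each tight triangle to a node. If $W$ exists, also delete $p$, $zv$ and $p'v$, and merge $p'$ and $z$ into one node. The edge $p'z$, if present, becomes an edge from this node to $v$.

A vertex is *saturated* if it is live with $d=5$, or dead with at least two edges and $d=2$, or the dead vertex of a rooted state. A node of $\Gamma$ is *rigid* if all its vertices are saturated, except that the node $v\in W$ is never rigid. The total value of the edges of $\Gamma$ at a rigid node is an integer:

| Rigid node | Total value |
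|---|---|
| free vertex | 5 |
| tight triangle | 3 |
| paired or dead vertex | 2 |
| $\{p',z\}$ | 1 |

A vector $g$ on the edges of $\Gamma$ is *balanced* if it sums to zero at every rigid node. We extend it to the tight sets as follows. Let $\gamma_u$ be the sum of $g$ over the edges that leave the tight set at $u$.

- On a triangle $\{a,b,c\}$ with $\gamma_a+\gamma_b+\gamma_c=0$, put $g(ab)=\gamma_c$, $g(ac)=\gamma_b$ and $g(bc)=\gamma_a$.
- On $W$, with $\gamma_{p'}+\gamma_z+g(p'z)=0$, put
$$g(p'v)=\gamma_z,\qquad g(zv)=-\gamma_v-\gamma_z,\qquad g(pz)=\gamma_v-g(p'z).$$

If the required equation fails, the node is not rigid. In that case first redefine $\gamma$ at one of its vertices with slack so that the equation holds.

The extension preserves the value of every tight set and the degree of every saturated vertex. Hence $y\pm\tau g$ are states for small $\tau>0$.

**Lemma 5.** Every reduced state satisfies one of the following.

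- **(A)** There is a nonzero *direction* $g$, supported on non-full edges, such that $y\pm\tau g$ are states for small $\tau>0$.
- **(B)** The vector $y$ is integral, there is no open vertex, and every live vertex is paired.
- **(C)** Some component is a cycle of free vertices with all values $5/2$.
- **(D)** The state is rooted and has no open vertex. The vertex $r$ has a single edge $rz$, the vertex $z$ is free, and one of the following holds.
  - **(D1)** An edge of value 2 joins $z$ to a paired vertex.
  - **(D2)** The vertex $z$ is the only free vertex. It lies on an odd cycle whose values, starting at $z$, are $\frac32,\frac12,\dots,\frac12,\frac32$. All other values are integers.

*Proof.* A nonzero balanced vector gives (A), so assume there is none. Then $\Gamma$ has no even cycle, and each component has at most as many edges as rigid nodes. So each component is either a tree with at most one non-rigid node, or has only rigid nodes and exactly one cycle, which is odd. Peeling off rigid leaves shows that all values off the cycles are integers. The values on the cycles are then multiples of $1/2$.

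*Suppose $p$ is open.* If $W$ does not exist, then $pz$ lies in a tree component, because $p$ is not rigid. Its value is an integer, a contradiction.

If $W$ exists and $v$ has slack, then $g(pz)=1$, $g(zv)=-1$ is a direction. If $v$ has no slack, let $e_v$ be the value leaving $W$ at $v$. Tightness gives
$$y(pz)=1+e_v-y(p'z).$$
All edges counted on the right meet the non-rigid node $v$ in $\Gamma$. So $y(pz)$ is an integer, again a contradiction.

*Now suppose there is no open vertex.* All edges of $\Gamma$ have value less than 3. A rigid leaf of $\Gamma$ is therefore a paired vertex or the vertex $r$ of a rooted state, and its edge has value 2. The other end of this edge is not in a tight triangle. If that end is paired or dead, the edge is a whole component of $\Gamma$, and we set it aside. Otherwise that end is free, and we call the edge a *link*.

Suppose a free vertex $z$ has two links. If one goes to $r$, we have (D1). Otherwise they go to paired vertices $p_1$ and $p_2$, and we put
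$$g(zp_1)=1,\qquad g(zp_2)=-1.\tag{1}$$
Each sign opens one of $p_1,p_2$ and gives slack to the other. No tight set is affected, and in a rooted state $\kappa(V)$ does not decrease. So (A) holds.

We may now assume that each free vertex has at most one link. Delete the links and their leaves from $\Gamma$. A rigid free vertex keeps value at least 3, and hence at least two edges. So no rigid leaf remains.

Each tree has thus become a single node. This node is not a free vertex, which would have $d\le2$. Nor is it a triangle, which would have no leaving edge. Both are impossible in a reduced state.

Every other component has become an odd cycle. A triangle node on such a cycle has two leaving edges of total value 3. They are half-integral, and less than 2 leaves the triangle at each vertex. So they have value $3/2$ and leave at different vertices. Then R4 applies, which is excluded. Hence there are no tight triangles.

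Suppose a vertex $z$ on a cycle has a link to a paired vertex $p$. Put
$$g(zp)=2,\qquad g=-1,+1,\dots,+1,-1\ \text{ around the cycle, starting at }z.\tag{2}$$
Only the degree of $p$ changes, and $p$ may become open. So (A) holds.

The only link that can remain is an edge $rz$. A free vertex without a link has two cycle edges of value more than 2, so both its neighbours are free. Follow the cycle from this vertex in both directions. We cannot reach $z$ from both sides, because its two cycle edges have total value 3. So the whole cycle consists of free vertices without links, which is (C).

Otherwise there is no free vertex except possibly $z$. On an odd cycle avoiding $z$, consecutive values sum to 2, so all values are 1. On a cycle through $z$, the values are as in (D2). This gives (B) or (D2). ∎

## 6. Exact rounding

**Proposition 6.** Every state is roundable. In particular, Theorem 2(a) holds.

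*Proof.* We may assume that there is at least one dead vertex, by adding an isolated one. Use induction on the number of live vertices, and then on the number of dead vertices.

Fix the vertex sets. It suffices to consider simple graphs. These states, viewed as vectors on the complete graph, form a finite union of polytopes.

Let $P$ be the convex hull of the linear forests with degree at most one at dead vertices. A state $y$ is roundable exactly when $y/3\in P$. Suppose some state is not. Since $P$ is down-closed, that state is separated from $3P$ by a vector $w\ge0$. Choose a state $y$ that lexicographically maximizes
$$\Big(w\cdot y,\ \sum_e y_e,\ \sum_e y_e^2\Big).$$
Then $y$ is not roundable and is not the midpoint of two other states.

By induction, R2–R4 do not apply, and R1 does not apply with $U\ne V$. If $V\neq\emptyset$ and $y(\delta(V))\le2$, there is only one dead vertex $r$, again by R1 and induction. If $\kappa(V)=2$, any slack at a vertex $v$ could be added to the edge $vr$. So by maximality the state is rooted in that case. By Lemma 4 it is not elementary.

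Thus $y$ is reduced, and we apply Lemma 5. Case (A) contradicts the choice of $y$. Case (C) contradicts (S3). In case (B), every live component is seeded by (S3), so Lemma 3 shows that $y$ is roundable.

*Case (D1).* Let $zp$ be the edge of value 2 and let $p'$ be the mate of $p$. Delete $r$ and $p$, and declare $z$ and $p'$ dead. This is a state with fewer live vertices and with $d(z)=1$, so it is roundable.

To its random solution add $pp'$. Add $pz$ exactly when $z$ has no edge, which happens with probability $2/3$. Then add $zr$ with probability $2/3$. This rounds $y$.

*Case (D2).* For $\theta\in[1,2]$, define $y^\theta$ by giving the cycle the values $\theta,2-\theta,\dots,\theta$ and giving $rz$ the value $5-2\theta$. Then $y=y^{3/2}$, and all live degrees remain 5.

The two cycle neighbours $u,v$ of $z$ are not mates, since otherwise R3 would apply to $y$. Consequently $y^\theta$ satisfies (S1), and satisfies (S2) for sets of at most three vertices.

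Let $\theta$ be the largest number in $[3/2,2]$ for which $y^\theta$ satisfies (S3) on all proper subsets of $V$. Since $y$ is reduced, $\theta>3/2$. So it suffices to round $y^1$ and $y^\theta$.

For $y^1$, delete $r$ and declare $z$ dead. The support of $y^1$ is that of $y$, so every live component is now adjacent to $z$. Apply Lemma 3 and add $rz$ to each solution.

For $y^\theta$, suppose first that some proper subset $U$ has $\kappa(U)=2$. Apply the construction of R1 to $U$. Both parts are states, because their live sets are proper subsets of $V$. Induction finishes this case.

Otherwise $\theta=2$. Delete $z$ and $r$. By (S3), every remaining component contains $u$ or $v$, and so is seeded. Colour the unit edges by Lemma 3.

The mate of $u$ has at most two unit edges. So in some colour, say 1, no path of that colour and full edges joins $u$ to $v$. Give $zu$ the colours 1 and 2, give $zv$ the colours 1 and 3, and give $zr$ the colour 2. A random colour class together with the full edges rounds $y^2$.

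Every case gives a contradiction. ∎

## 7. The algorithm: proof of Theorem 2(b)

Delete isolated vertices, so that there are at most $2m$ vertices. Fix a large constant $L$ and a much larger constant $K$. Constants in $O(\cdot)$ are absolute unless a subscript is shown.

### Cells and rules

A *cell* is a component of the subgraph of full edges, possibly a single vertex. Its *bag* is the set of original vertices it represents. A *pattern* at a cell is a set of incident non-full edges that, together with the full edges, obeys the degree bounds of a solution on that cell.

Each cell stores a *rule*. Given a pattern $A$, the rule returns a random forest on the bag with three properties:

- It contains the originally full edges of the bag.
- Together with $A$, it has degree at most two on the bag.
- Its edge marginals are affine functions of the incidence vector of $A$.

The initial rules are trivial. When an edge becomes full, we combine the two rules and include that edge in both patterns. After a reduction, we compose its lift with the old rules.

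This preserves all three properties, because every lift is affine. The lift of R2 is constant, and that of R4 is given by an affine formula. The lifts of R1 and R3 depend only on a choice of at most one edge.

To *discard* a cell, set its bag aside. At the end, its rule will be run on an independent random pattern with marginals $y/3$. Such a pattern exists by (S1). Attach each incident non-full edge to its own new dead vertex with an empty bag, and mark the edge *void*. Void edges keep their values and still serve as inputs to the other rules, but they are never output.

A set $U\subseteq V$ is *small* if the bags of the cells meeting it contain at most $4L$ vertices in total. We maintain (S1) and (S2), but we maintain (S3) only for small sets. Bags with more than $L$ vertices are discarded at once, so every set of at most four live vertices is small.

The verification in Section 4 still applies, because it compares a new set with an old set representing the same original vertices. Lemma 5 also applies. Its proof uses the cut condition only for sets of at most four vertices, and to ensure that the imposed inequalities (S3) are strict. We apply R1 even when $U=V$ and treat no state as rooted, so case (D) does not arise.

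### The process

A *move* uses two vectors $g^+$ and $g^-$, normally $g$ and $-g$. For each sign, let $\tau_\pm>0$ be the first step length at which one of the following happens:

- an edge reaches value 0 or 3;
- a set becomes tight;
- $\kappa(U)$ falls to 2 for a small set $U$;
- a degree rises to its bound.

Move to $y+\tau_+g^+$ with probability $\tau_-/(\tau_++\tau_-)$, and to $y+\tau_-g^-$ otherwise.

Repeat the first applicable step in the following list.

1. Discard a cell whose bag has more than $L$ vertices.
2. Make a move that shifts value between two parallel edges until one vanishes.
3. Apply R2, R3 or R4, or apply R1 to a small set and keep the outer state.
4. If $\Gamma$ has a path of $K$ edges that avoids the nodes of $W$, make a *truncated move* on it, as defined below.
5. Move along a direction from the proof of Lemma 5. If it comes from a balanced vector, choose one of minimal support.
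6. In case (C) of Lemma 5, discard one vertex of the cycle.

In step 3, the inner state of R1 satisfies all of (S3) and has at most $4L$ live vertices. It has polynomially many solutions, so linear programming finds the distribution promised by Proposition 6.

For a truncated move, put alternating values $\pm1$ on the path. Extend them inside the triangles at its inner nodes as in Section 5, and call the result $g$. Obtain $g^\pm$ from $\pm g$ by replacing any positive entry on the first or last edge by zero. This move increases no degree and preserves the value of every tight set. The expected change is zero on every edge except the first and the last.

The support of a minimal balanced vector is an even cycle, or a possibly trivial path with an odd cycle or a non-rigid node at each end. Its entries can be taken in $\{0,\pm1,\pm2\}$. Since step 4 has priority over step 5, every move changes $O(K)$ edges, along vectors with bounded integer entries.

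### Running time

There are $O(m)$ reductions, since each removes a live vertex or an edge.

There are $O(m/L)$ discards. Step 1 sets aside more than $L$ original vertices. The cycle in step 6 is not small, and its vertices never again lie on a cycle of live vertices.

Call a move *major* if it ends with one of the first three events in the list above. Each edge reaches 0 or 3 at most once, and $\kappa(U)=2$ triggers a reduction or a discard. Moves keep tight sets tight, and tight sets are disjoint in reduced states. A tight set disappears only when a reduction or discard involves one of its vertices, and these operations involve $O(m)$ live vertices in total. Hence there are $O(m)$ major moves.

The moves in steps 2 and 4, and the moves along (1) and (2), are major. Any move that is not major saturates a new vertex and keeps saturated vertices saturated. So there are $O(m^2)$ steps.

Each move multiplies the common denominator of $y$ by an integer of size $O(K)$. All numbers therefore have polynomial length.

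### Error analysis

Fix $w\in[0,1]^E$, and give void edges weight zero. Let $X$ be the sum of

- $w_ey_e/3$ over the current non-full edges, and
- the expected weights returned by all rules, including those set aside, evaluated at the marginals $y/3$.

Initially $X=w\cdot y/3$. Reductions do not change $X$, and a discard changes it by at most 2. During a move, $X$ is affine in $y$. Each edge affects at most two bags, so the coefficients have absolute value at most $(2L+1)/3\le L$.

Let $\Phi=\sum_e y_e^2$, summed over the original edges, where an edge absorbed into a bag keeps its last value. Then $0\le\Phi\le9m$. An ordinary move has $\mathbb E\,\Delta\Phi=\mathbb E\|\Delta y\|_2^2$. For each of the $O(m)$ truncated moves, this holds up to an additive constant. Therefore
$$\mathbb E\sum_{\text{moves}}\|\Delta y\|_2^2=O(m).\tag{3}$$

A truncated move with step length $\tau$ has $\|\Delta y\|_2^2\ge(K-2)\tau^2$. By (3) and Cauchy–Schwarz, the expected sum of these step lengths is $O(m/\sqrt K)$. Only the two end edges of such a move have nonzero expected change. So the moves contribute a total drift of $O(Lm/\sqrt K)$ to $X$ in expected absolute value.

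Every move satisfies $(\Delta X)^2=O(L^2K)\,\|\Delta y\|_2^2$. By (3), the martingale part of $X$ has variance $O(L^2Km)$. At termination,
$$\mathbb E\,|X-w\cdot y/3|=O\big(m/L+Lm/\sqrt K+L\sqrt{Km}\big).\tag{4}$$

### The final colouring

The process stops in case (B). Each pair is adjacent to at most four other pairs. Using a spanning tree, split every live component with at least $L$ pairs into regions of between $L$ and $5L$ pairs. Every other live component is a single region.

Discard one pair from each unseeded region. Such a region either has at least $L$ pairs, or is a whole component that is not small, because R1 does not apply. So there are $O(m/L)$ further discards, and (4) remains valid. What remains of these regions splits into seeded regions.

The graph now has bounded degree. Assign the regions greedily to $O_L(1)$ phases, so that regions in the same phase are at distance more than $10L$. Process the phases in order. For each region, choose uniformly among the colourings allowed by Lemma 3 with $\ell=L$. This choice depends only on colours within distance $2L+2$ of the region.

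The procedure is invariant under permutations of the colours. So each non-full edge $e$ has a copy of colour 1 with probability $y_e/3$. Moreover, this event depends on the random choices of only $O_L(1)$ nearby regions.

Use the edges of colour 1 as patterns, and run all rules independently. Take the non-void edges of colour 1 together with the non-void edges returned by the rules. Conditioned on the final state, this graph has expected weight $X$. Its weight is a sum of $O(m)$ terms of size at most $L$, each independent of all but $O_L(1)$ others. So its variance is $O_L(m)$.

The graph has maximum degree two. Each of its cycles projects to a cycle of colour 1, and therefore has more than $L$ edges of that colour. Delete one such edge from each cycle, at a total cost of at most $m/L$.

The result is a linear forest $F$ containing all originally full edges, and
$$\mathbb E\,|w(F)-w\cdot y/3|=O\big(m/L+Lm/\sqrt K\big)+O_{L,K}(\sqrt m).$$
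For suitable $L$, $K$ and $C$, this is at most $\varepsilon m+C$. ∎

## 8. Proof of Theorem 1

Let $Q$ be the set of vectors $x\ge0$ that satisfy $x[U]\le|U|-1$ for all nonempty $U$, together with the degree constraints. In the undirected case these say that each degree is at most 2, and we put $\alpha=5/6$. In the directed case they say that each indegree and outdegree is at most 1, and we put $\alpha=2/3$. In that case, a linear forest means a union of disjoint directed paths. Linear programs over $Q$ are solvable in polynomial time.

Theorem 2 applies to $\alpha x$ for every $x\in Q$.

*Undirected graphs.* Take $y=\frac52x$.

*Directed graphs.* Replace each vertex $v$ by a full edge $v^{\rm in}v^{\rm out}$ of weight zero. Replace each arc $uv$ by an edge $u^{\rm out}v^{\rm in}$ of value $2x_{uv}$. The graph is bipartite and has degrees at most 5, so 3-sets have value at most 5. A set that splits a full edge has $\kappa\ge3$. A union of $s$ full edges has
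$$\kappa\ge10s-6s-4(s-1)=4.$$
So the hypotheses of Theorem 2 hold. A linear forest containing all full edges corresponds to disjoint directed paths.

The next lemma removes the dependence of the error on $m$.

**Lemma 7.** For all $k$ and $\xi>0$ there are $\eta>0$ and a randomized polynomial-time algorithm with the following property. Given $x\in Q$ and weights with $0\le w_i(e)\le\eta$ and $w_i\cdot x\le1$, it returns a linear forest $F$ in the support of $x$ such that
$$\mathbb E\max\{0,\ \alpha\, w_i\cdot x-w_i(F)\}\le\xi\qquad(i=1,\dots,k).$$

*Proof.* It suffices to obtain the bound $O(\xi)$ for $\xi\le1$. We choose constants $N,q,\varepsilon',\eta$ in this order.

*Step 1: bounded degree.* Given a point of a matroid polytope, one can sample in polynomial time an independent set with these marginals and with pairwise nonpositive covariances [3, Theorem 1.1]. Sample $N$ independent forests from $x$ in this way, and take their average. The average satisfies all forest constraints. Each of its weights has mean $w_i\cdot x$ and variance at most $\eta$.

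Delete all edges of every degree constraint that is exceeded by more than $\xi$. To bound the loss, condition on an edge lying in one particular forest, and consider one of its two degree constraints. That forest has at most 3 edges in the constraint in expectation. The count from the other forests has variance at most $2N$. By the inequalities of Markov and Chebyshev, the constraint is exceeded with probability at most
$$\frac{6}{\xi N}+\frac{8}{\xi^2N},$$
which is at most $\xi$ for large $N$.

Divide by $1+\xi$ to obtain $x'\in Q$. The expected loss in each objective is $O(\xi)+\sqrt\eta$. Each vertex meets at most $4N$ edges of the support of $x'$.

Put $u_e=\sum_iw_i(e)$, and drop the edges with $u_e=0$. Let $S$ be the sum of $u_e$ over the support. Then $\mathbb ES\le kN$.

*Step 2: comparable weights.* Give edge $e$ the level $\lfloor\log_qu_e\rfloor$. Delete the residue class of levels modulo $q$ that has the least total $u$-weight. The remaining levels form blocks of $q-1$ consecutive levels. Delete every edge that shares a vertex with an edge of a heavier block.

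Edges in different blocks differ in $u$-weight by a factor of more than $q$. So the total loss is at most $(1+8N)S/q$, whose expectation is at most $\xi$ for large $q$.

The blocks are now vertex-disjoint. Let block $B$ have $m_B$ edges and largest $u$-weight $u_B$. Then
$$\sum_Bu_Bm_B\le q^qS,\qquad\sum_Bu_B\le2k\eta.$$

*Step 3: rounding.* Apply Theorem 2(b) with accuracy $\varepsilon'$ to each block, with weights $w_i/u_B$. In the directed case the split graph has at most $3m_B$ edges. The total expected error is at most
$$3\varepsilon'q^qkN+2Ck\eta.$$
Choose $\varepsilon'$ and then $\eta$ small enough. ∎

Now let $\varepsilon>0$ be small, and take $\eta$ from Lemma 7 with $\xi=\varepsilon/(2k)$. Instances of bounded size are solved by enumeration. Fix a tour $R$, and ignore the objectives with $w_i(R)=0$.

Let $H_0$ consist of the $\lceil1/\eta\rceil$ heaviest edges of $R$ in each objective. Obtain $H_{j+1}$ from $H_j$ by adding all adjacent edges of $R$. The layers $H_{j+1}\setminus H_j$ are disjoint, so some $j\le k/\varepsilon$ satisfies
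$$w_i(H_{j+1}\setminus H_j)\le\varepsilon w_i(R)\qquad\text{for all }i.$$
Put $H=H_j$ and $R'=R\setminus H_{j+1}$. Then $H$ is a linear forest of bounded size, and $R'$ is a linear forest that avoids the vertices of $H$. Every edge of $R'$ satisfies $w_i(e)\le\eta w_i(R)$.

The algorithm enumerates polynomially many guesses for the following data:

- the set $H$ and the set of ignored objectives;
- powers of two $M_i$ with $w_i(R)\le M_i\le2w_i(R)$;
- multiples $B_i$ of $\varepsilon M_i$ with $w_i(R')-\varepsilon M_i\le B_i\le w_i(R')$.

For each guess, keep the edges that avoid the vertices of $H$ and satisfy $w_i(e)\le\eta M_i$ for all $i$. On these edges, find $x\in Q$ with $w_i\cdot x\ge B_i$ for all $i$. For the correct guess, $R'$ shows that such an $x$ exists.

Apply Lemma 7 to the weights $w_i/\max\{M_i,w_i\cdot x\}$. By Markov's inequality and a union bound, with probability at least $1/2$ every objective satisfies
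$$w_i(F)\ge(\alpha-\varepsilon)\,w_i\cdot x-\varepsilon M_i.$$
In that case
$$w_i(H\cup F)\ge(\alpha-O(\varepsilon))\,w_i(R)\qquad\text{for all }i.$$
Complete the linear forest $H\cup F$ to a tour arbitrarily.

Repeat the rounding for each guess a number of times logarithmic in the number of guesses, and output all tours. With probability at least $1/2$, every feasible guess succeeds at least once. The output is then an $(\alpha-O(\varepsilon))$-approximate Pareto set. Rescaling $\varepsilon$ proves Theorem 1. ∎
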